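\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\bf Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\Deg}{{\rm Deg}}
\newcommand{\Reg}{{\rm Reg}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cR}{\mathcal R}
\newcommand{\head}[1]{\medskip\noindent{\sc #1}}

\begin{document}

\title[Sharp mixing rates in nonpositive curvature]{Sharp mixing rates for geodesic flows on\\ smooth nonpositively curved surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

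\begin{abstract}
We determine the mixing rate of the Liouville measure for the geodesic flow of every smooth closed nonpositively curved surface of genus at least two. Correlations of H\"older observables are always $O(1/t)$, and their leading term comes from the orbits that stay close to flat geodesics. We compute this term for flat cylinders and for flat geodesics of finite order, which gives exact asymptotics for the examples of Lima, Matheus and Melbourne. We also prove that on a smooth surface of this kind every flat geodesic is closed.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

This paper describes the asymptotics of correlations for geodesic flows on surfaces of nonpositive curvature.

Throughout, $S$ is a closed connected oriented surface of genus at least two, with a $C^4$ metric of curvature $K\le0$ and area $|S|$. We write $g_t$ for the geodesic flow on $M=T^1S$ and $\mu$ for the Liouville probability measure. A geodesic is \emph{flat} if $K$ vanishes identically along it, and $\Deg\subset M$ is the set of vectors tangent to flat geodesics. For $\phi,\psi:M\to\R$ and $U\subset M$, put
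$$
\phi_0=\phi-\int\phi\,d\mu,\qquad
\rho_{\phi,\psi}(t)=\int_M\phi_0\cdot(\psi_0\circ g_t)\,d\mu,\qquad
U_t=\{x:g_{[0,t]}x\subset U\}.
$$

\begin{theorem}\label{thm:main}
Assume that the metric is $C^\infty$, or that it is $C^4$ and all its flat geodesics are closed. Let $U$ be a sufficiently small open neighborhood of $\Deg$. Then $\mu(U_t)=O(t^{-1})$. Moreover, if $a\ge1$ and $\mu(U_t)=O(t^{-a})$, then for all H\"older $\phi,\psi:M\to\R$ and all $\epsilon>0$,
\begin{equation}\label{eq:main}
\rho_{\phi,\psi}(t)=\int_{U_t}\phi_0\cdot(\psi_0\circ g_t)\,d\mu+O\big(t^{-a-1+\epsilon}\big)\quad\text{as }t\to\infty.
\end{equation}
In particular $\rho_{\phi,\psi}(t)=O(t^{-a})$, and in all cases $\rho_{\phi,\psi}(t)=O(t^{-1})$.
\end{theorem}

The smooth case needs no hypothesis on flat geodesics because of the next result.

\begin{theorem}\label{thm:closed}
If the metric is $C^\infty$, then every flat geodesic is closed, and the prime flat geodesics lie in finitely many free homotopy classes.
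\end{theorem}

In the setting of Theorem~\ref{thm:main}, $\Deg$ is a finite disjoint union of \emph{cylinders} $\cC\cong(\R/\ell\Z)\times[0,w]$, on which $g_t(s,y)=(s+t,y)$. Here $\ell=\ell_\cC$ is the length and $w=w_\cC\ge0$ is the width. A cylinder of width zero is a single closed orbit, and opposite orientations are counted separately. We say that a cylinder of width zero has \emph{order} $r$ if, in Fermi coordinates $(s,y)$ along its geodesic,
$$
-K(s,y)=(q(s)+o(1))|y|^{r-2}\quad\text{as $y\to0$, uniformly in $s$,}
$$
with $q$ continuous and not identically zero. Necessarily $r\ge4$. In this case we set $\beta_\cC=\frac1{r(r-1)\ell}\int_0^\ell q(s)\,ds$.

\begin{theorem}\label{thm:asymp}
Let $S$ be as in Theorem~\ref{thm:main} and let $\phi,\psi$ be H\"older.
\begin{enumerate}[{\rm (1)}]
\item Suppose that $\Deg\ne\emptyset$ and that every cylinder has an order. Let $r$ be the largest order and $a=\frac{r+2}{r-2}$. Then
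$$
\rho_{\phi,\psi}(t)=\frac{c_r}{2\pi|S|\,t^{a}}\sum_{\cC\text{ of order }r}\beta_\cC^{-\frac2{r-2}}\int_0^{\ell}\phi_0(s,0)\,\psi_0(s+t,0)\,ds+o(t^{-a}),
$$
where, with ${\rm B}$ denoting Euler's beta function,
$$
c_r=\frac2a\Big(\frac{\sqrt2}{r}\Big)^{a+1}\Big[{\rm B}\big(\tfrac1r,\tfrac12-\tfrac1r\big)^{a+1}+{\rm B}\big(\tfrac12,\tfrac12-\tfrac1r\big)^{a+1}\Big].
$$
\item With no further assumption,
$$
\rho_{\phi,\psi}(t)=\frac1{2\pi|S|\,t}\sum_\cC\int_0^\ell\!\!\int_0^w\!\!\int_0^w\phi_0(s,y)\,\psi_0(s+t,y')\,dy\,dy'\,ds+o(t^{-1}).
$$
\item Suppose that the metric is $C^\infty$ and that some cylinder has no order. If $\phi,\psi$ vanish near $\Deg$ and have nonzero means, then $|\rho_{\phi,\psi}(t)|=t^{-1+o(1)}$.
\end{enumerate}
\end{theorem}

\begin{remark}\label{rmk:LMM}
Lima, Matheus and Melbourne \cite{LMM1} studied surfaces whose curvature vanishes only on the waist of a surface of revolution with profile $1+|y|^r$, $r\in[4,\infty)$. They obtained the bound $O(t^{-a+\epsilon})$ when one observable has many derivatives in the flow direction, and they conjectured that the optimal rate is $t^{-a}$. Theorem~\ref{thm:asymp}(1) applies to these surfaces with two cylinders, $\ell=2\pi$ and $\beta_\cC=1$. It proves the conjecture for all H\"older observables. For example, if $\phi$ and $\psi$ vanish on $\Deg$, then
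$$
\lim_{t\to\infty}t^a\rho_{\phi,\psi}(t)=\frac{2c_r}{|S|}\int\phi\,d\mu\int\psi\,d\mu.
$$
In \cite{LMM2} the same authors inserted a flat cylinder at the waist, with $r\ge5$. They proved the bound $O(t^{-1})$ for sufficiently smooth observables and showed that it cannot be improved to $o(t^{-1})$. Theorem~\ref{thm:asymp}(2) gives the asymptotics in that case.
\end{remark}

\begin{remark}
If $\Deg=\emptyset$, the flow is Anosov and mixes exponentially by Dolgopyat's theorem \cite{D1}. For smooth metrics every order is an even integer. Hence a smooth surface has one of four rates: exponential; $t^{-1-2/n}$ for an integer $n\ge1$; $t^{-1+o(1)}$ but $o(t^{-1})$; or $t^{-1}$. The last occurs exactly when there is a cylinder of positive width. Only the first two occur for analytic metrics.
\end{remark}

\begin{remark}
We do not treat metrics that are less than $C^4$, such as the profile $1+|y|^r$ with $2<r<4$. We also do not know whether Theorem~\ref{thm:closed} holds for $C^4$ metrics. It fails for $C^{3,1/3}$ metrics, by an example of Qiu \cite{Qiu}.
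\end{remark}

Pesin \cite{Pesin} showed that $g_t$ is ergodic on the complement of $\Deg$. That $\mu(\Deg)=0$ in general was proved only recently, by F.~Rodriguez Hertz, J.~Rodriguez Hertz and Wu \cite{RRW}. Theorem~\ref{thm:closed} answers a stronger question, which \cite{RRW} attributes to A.~Katok and records as open. Its conclusion was known when $\{K<0\}$ has finitely many components \cite{Wu}, and flat strips were known to be periodic \cite{CX}. Our proof uses the comparison of successive Fourier modes by means of the Guillemin--Kazhdan identity \cite{GK}. This comparison was first applied to $\Deg$ by Lefeuvre \cite{Lef}, and it is the basis of \cite{RRW}. Those papers apply it to the indicator function of $\Deg$. We apply it to a cutoff of a thin neighborhood of a minimal set, and compare the outcome with a lower bound for the volume of that neighborhood.

Exact asymptotics of correlations for nonuniformly expanding maps come from the operator renewal theory of Sarig \cite{Sarig} and Gou\"ezel \cite{Gou}. Melbourne and Terhesiu \cite{MT} extended the theory to semiflows, and \cite{BMT} gives lower bounds for invertible maps. For flows, \cite{BBM} gives the upper bounds used in \cite{LMM1,LMM2}. Our Theorem~\ref{thm:abstract} builds on this work. It treats flows and H\"older observables of arbitrary support. Its high frequency estimate is a version of Dolgopyat's argument \cite{D2}, and the required nonintegrability comes from the contact structure, as in \cite{Chernov,Liv}.

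We do not use the Young tower of \cite{LMM1}. Instead we transport a Markov partition from a hyperbolic metric through the circle at infinity. Distortion is controlled by one geometric fact: the curvature of horocycles is locally Lipschitz off $\Deg$ (Proposition~\ref{prop:Lip}). Earlier regularity results \cite{GW,LMM2} restrict the way in which $K$ vanishes. Ours does not, because we estimate Jacobi fields by the area between a geodesic and its image under a deck transformation.

Section~\ref{sec:geometry} contains geometric preliminaries. In Section~\ref{sec:axioms} we state four axioms for suspension flows and derive asymptotics from them. Section~\ref{sec:neck} studies passages near a cylinder and the regularity of horocycles. Theorem~\ref{thm:closed} is proved in Section~\ref{sec:closed}. In Section~\ref{sec:section} we build a cross-section and verify the axioms, and Section~\ref{sec:proofs} completes the proofs of Theorems~\ref{thm:main} and~\ref{thm:asymp}.

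We write $A\ll B$ for $A=O(B)$, and $A\approx B$ if $A\ll B\ll A$. We put $\langle t\rangle=1+|t|$.

\section{Geometry of nonpositively curved surfaces}\label{sec:geometry}

The facts recalled without proof in this section can be found in \cite{Ballmann,BH,Eberlein}. Let $\pi$ be the footpoint map, $\Reg=M\setminus\Deg$ and $\kappa=-K$. Let $\wt S$ be the universal cover and $\Gamma$ its deck group. Since $\kappa$ is nonnegative and $C^2$, we have $|d\kappa|\ll\sqrt\kappa$, so $\sqrt\kappa$ is Lipschitz; cf.\ \cite[Lemma~3.2]{GW}.

\subsection{Jacobi fields}
For $x\in M$, consider the equation $J''=\kappa(\pi g_tx)J$ on $[0,\infty)$. Let $f=f_x$ be the solution with $f(0)=0$, $f'(0)=1$, and let $j=j_x$ be the bounded solution with $j(0)=1$. Then $f$ is convex, $j$ is positive and nonincreasing, and $f'j-fj'=1$. Hence
\begin{equation}\label{eq:jf}
j(t)\le\frac1{f'(t)}\le\frac t{f(t)}\le1.
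\end{equation}

\head{Curvatures of horocycles:} Put $k_-(x)=-j_x'(0)$ and $k_+(x)=k_-(-x)$. These are the curvatures of the stable and unstable horocycles of $x$. They are continuous and nonnegative. The flow multiplies arclength on stable horocycles by
$$
j_x(t)=\exp\Big[-\int_0^tk_-(g_ux)\,du\Big].
$$

\begin{lemma}\label{lem:hardy}
Let $\kappa\ge0$ be any continuous function on $[0,T]$, and let $f''=\kappa f$, $f(0)=0$, $f'(0)=1$. If $\zeta\ge0$ is nonincreasing, then $\int_0^T\zeta\sqrt\kappa\,f/f'\le\int_0^T\zeta$.
\end{lemma}

\begin{proof}
The function $\varrho=f/f'\ge0$ satisfies $\varrho(0)=0$ and $\varrho'=1-\kappa\varrho^2$. So $\int_0^t\kappa\varrho^2\le t$, and $\int_0^t\sqrt\kappa\,\varrho\le t$ by Cauchy--Schwarz. This is the claim for $\zeta=1_{[0,t]}$. The general case follows by superposition.
\end{proof}

\subsection{Fermi coordinates}
A geodesic of $\wt S$ defines global coordinates $(s,y)$, where $y$ is the signed distance to the geodesic and $s$ is the parameter of the nearest point on it. The metric is $G^2ds^2+dy^2$, where $G_{yy}=\kappa G$, $G(s,0)=1$ and $G_y(s,0)=0$. Let $\vt$ be the angle of a unit vector with $\partial_s$. The Liouville volume is $G\,ds\,dy\,d\vt$, and along any geodesic
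\begin{equation}\label{eq:geod}
s'=\frac{\cos\vt}G,\qquad y'=\sin\vt,\qquad y''=\frac{G_y}G\cos^2\vt.
\end{equation}
Since $G$ increases with $|y|$ on each side of $y=0$,
\begin{equation}\label{eq:hess}
\|\nabla^2y\|=\frac{|G_y|}G,\qquad 0\le\frac{G_y}{yG}(s,y)\le\max_{0\le u\le1}\kappa(s,uy).
\end{equation}
Along a geodesic, $|y|$ is convex, and $\cos\vt$ either never vanishes or vanishes identically.

The next lemma shows that Jacobi fields must grow along a geodesic that bounds a small area with another one.

\begin{lemma}\label{lem:two}
Let $c,\bar c$ be geodesics of $\wt S$, and let $z(t)$ be the signed distance from $c(t)$ to $\bar c$. Suppose that $z(0)\ne0$, and put $A=\int_0^T|z|$ and $f=f_{c'(0)}$. Then
$$
\int_0^T\frac{t}{f(t)}\,dt\le\frac{6Ae^{CA}}{|z(0)|},
$$
where $C$ depends only on $S$.
\end{lemma}

\begin{proof}
We may assume $z(0)>0$. Put $\kappa_0=\kappa\circ c$. By \eqref{eq:geod}, \eqref{eq:hess} and the Lipschitz property of $\sqrt\kappa$, we have $z''=\kappa_1z$, where $\kappa_1\ge0$ is continuous and
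$$
\sqrt{\kappa_1}\le\sqrt{\kappa_0}+\zeta,\qquad \zeta={\rm Lip}(\sqrt\kappa)\,|z|.
$$
Let $f_1''=\kappa_1f_1$, $f_1(0)=0$, $f_1'(0)=1$. Then $(z/f_1)'=-z(0)/f_1^2$. On $[t/2,t]$ the function $f_1$ lies below its chord, so
$$
\frac{z(0)\,t/2}{f_1(t/2)f_1(t)}\le z(0)\int_{t/2}^t\frac1{f_1^2}=\frac{z(t/2)}{f_1(t/2)}-\frac{z(t)}{f_1(t)}\le\frac{|z(t/2)|+|z(t)|}{f_1(t/2)}.
$$
It follows that $\int_0^Tt/f_1(t)\,dt\le6A/z(0)$.

It remains to prove that $f_1(t)\le e^{CA}f(t)$ for each $t\in(0,T]$. For $\lambda\in[0,1]$ put $\kappa^\lambda=(\sqrt{\kappa_0}+\lambda\zeta)^2$. Let $F,\bar F$ solve $J''=\kappa^\lambda J$ with $F(0)=\bar F(t)=0$, $F'(0)=1$ and $\bar F'(t)=-1$. On $[0,t]$ their Wronskian is $F'\bar F+F|\bar F'|=F(t)$. Variation of constants gives
$$
\partial_\lambda\log F(t)=\int_0^t2\zeta\sqrt{\kappa^\lambda}\,\frac{F\bar F}{F'\bar F+F|\bar F'|}
\le2\int_0^t\zeta\sqrt{\kappa^\lambda}\,\min\Big\{\frac F{F'},\frac{\bar F}{|\bar F'|}\Big\}.
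$$
Split $[0,t]$ at a minimum point of the convex function $\zeta$. Apply Lemma~\ref{lem:hardy} to $F$ on the first part, and to $\bar F$ with time reversed on the second. This gives $\partial_\lambda\log F(t)\le2\int_0^t\zeta\le CA$. Finally, $F=f$ for $\lambda=0$, and $F\ge f_1$ for $\lambda=1$ by Sturm comparison.
\end{proof}

\subsection{The circle at infinity and cylinders}\label{ss:boundary}
The space $\wt S$ is Gromov hyperbolic. Thus there is $R>0$ such that, for every geodesic $\gamma$:
\begin{enumerate}[(H1)]
\item A segment whose endpoints project to points of $\gamma$ at least $R$ apart passes within distance $R$ of $\gamma$.
\item If both endpoints of a segment are within distance $D$ of $\gamma$, then its points at distance at least $D+R$ from both endpoints are within distance $R$ of $\gamma$.
\end{enumerate}

Let $\partial^2$ be the set of pairs of distinct points at infinity, and let $(x^-,x^+)\in\partial^2$ be the endpoints of $x\in T^1\wt S$. Let $b_\eta$ be the Busemann function of $\eta$, normalized to vanish at a base point $o$. It is $C^2$, the vector $x=-\nabla b_\eta$ points to $\eta$, and the Hessian of $b_\eta$ on $x^\perp$ is $k_-(x)$. The map
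\begin{equation}\label{eq:hopf}
x\mapsto(x^-,x^+,-b_{x^+}(\pi x))\in\partial^2\times\R
\end{equation}
is continuous, proper and onto. Geodesics with the same endpoints bound a flat strip. So \eqref{eq:hopf} maps the lift of $\Reg$ homeomorphically onto $(\partial^2\setminus\mathcal D)\times\R$, where $\mathcal D$ is the closed set of endpoint pairs of flat geodesics. The image of the Liouville volume is $L\times dt$, where $L$ is a $\Gamma$-invariant Radon measure of full support on $\partial^2$.

\head{Cylinders:} Lift an oriented flat closed geodesic to $\wt S$. The stabilizer of its endpoints is generated by an element $h\in\Gamma$ that translates it forward by some $\ell>0$. The geodesics with these endpoints are the axes of $h$. They fill a flat strip $\{0\le y\le w\}$ in suitable Fermi coordinates, with $w\ge0$, and $h(s,y)=(s+\ell,y)$. The associated \emph{cylinder} and its standard neighborhoods are
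$$
\cC=\{0\le y\le w,\ \vt=0\}/\langle h\rangle,\qquad
U_\cC(\ve)=\{-\ve<y<w+\ve,\ |\vt|<\ve\}/\langle h\rangle.
$$
The compact set $\cC$ embeds in $M$, and hence so does the closure of $U_\cC(\ve)$ for small $\ve$. An orbit that stays in this closure for all time lifts to a geodesic at bounded distance from the strip, so it lies in $\cC$.

\section{Axioms for sharp mixing rates}\label{sec:axioms}

This section is independent of the geometry.

\subsection{The axioms}
Take a strongly connected directed graph with finitely many vertices and at most countably many edges. Let $Y$ be the set of bi-infinite paths $y=(y_n)_{n\in\Z}$, let $F$ be the left shift, and let $Y_i$ be the set of paths for which $y_0$ starts at the vertex $i$. Each $Y_i$ is a product: we write $y=(\xi,\eta)$, with \emph{past} $\xi=(y_n)_{n<0}$ and \emph{future} $\eta=(y_n)_{n\ge0}$. A finite path $w$ of length $|w|$ defines a cylinder set $[w]$; for the empty path at $i$ this is $Y_i$. Let $\nu$ be an invariant probability measure with all $\nu[w]>0$, and let $\tau:Y\to(0,\infty)$. We assume the following, for some $C>0$, $\theta\in(0,1)$ and $p\ge2$.

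\head{(A1) Product structure.} For every path $w_1ww_2$, with $w$ possibly empty,
$$
\left|\log\frac{\nu[w_1ww_2]\,\nu[w]}{\nu[w_1w]\,\nu[ww_2]}\right|\le C\theta^{|w|}.
$$

\head{(A2) Roof function.} We have $\inf\tau>0$, and $|\tau(y)-\tau(y')|\le C\theta^n$ whenever $n\ge0$ and $y_k=y'_k$ for $0\le k\le n$.

\medskip
By (A1), the measure $\nu|_{Y_i}$ has a density, bounded above and below, with respect to the product of its marginals. By (A2), $\tau$ depends only on the future, and on each $Y_i$ we can define
$$
\Delta(\xi;\eta,\eta')=\sum_{n\ge1}\big[\tau(F^{-n}(\xi,\eta))-\tau(F^{-n}(\xi,\eta'))\big],\quad
D=\Delta(\xi;\eta,\eta')-\Delta(\xi';\eta,\eta').
$$

\head{(A3) Temporal distance.} For each $i$, if $\xi,\xi',\eta,\eta'$ are drawn independently from the normalized marginals of $\nu|_{Y_i}$, then the law of $D$ is absolutely continuous.

\head{(A4) Tails.} $\nu(\tau>t)\ll t^{-p}$.

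\medskip
Let $F_t$ be the suspension flow on $Y^\tau=\{(y,u):0\le u<\tau(y)\}$. It preserves $\mu=(\nu\times du)/\bar\tau$, where $\bar\tau=\int\tau\,d\nu$. Put $N_t=\{(y,u):u+t<\tau(y)\}$. A bounded function $\phi$ on $Y^\tau$ is \emph{regular} if:
\begin{enumerate}[$\circ$]
\item $|\phi\circ F_t-\phi|\ll|t|^\alpha$ for some $\alpha\in(0,1]$;
\item $|\phi(y,u)-\phi(y',u)|\ll\theta^n$ whenever $y_k=y_k'$ for $|k|\le n$ and both values are defined.
\end{enumerate}

\begin{theorem}\label{thm:abstract}
Assume {\rm (A1)--(A4)}. If $\phi,\psi$ are regular and have mean zero, then for every $\epsilon>0$,
$$
\int\phi\cdot(\psi\circ F_t)\,d\mu=\int_{N_t}\phi\cdot(\psi\circ F_t)\,d\mu+O(t^{-p+\epsilon}).
$$
\end{theorem}

\subsection{Twisted transfer operators}
For a function $v$ of the future, let $|v|_\theta$ be the least constant such that $|v(\eta)-v(\eta')|\le|v|_\theta\theta^n$ whenever $\eta,\eta'$ start at the same vertex and share their first $n\ge0$ edges. Put $\|v\|=|v|_\infty+|v|_\theta$. Let $P$ be the transfer operator of the one-sided shift with respect to $\nu$. Write $P_bv=P(e^{-ib\tau}v)$ for $b\in\R$, and $\tau_n=\sum_{k=0}^{n-1}\tau\circ F^k$.

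By (A1), the one-sided shift is a Gibbs--Markov map with finitely many images. We use the following standard consequences; see \cite{AD} and \cite{MT}.
\begin{enumerate}[(P1)]
\item In $P^n$, the inverse branch along a path $w$ has weight $\approx\nu[w]$ on its domain, and the logarithms of these weights have uniformly bounded seminorms.
\item $|P_b^nv|_\infty\le|v|_\infty$ and $|P_b^nv|_\theta\le C_1\langle b\rangle|v|_\infty+\theta^n|v|_\theta$, with $C_1\ge1$.
\item If $d$ is the period of the graph, then $P^{dn}$ converges exponentially fast in norm to the conditional expectation on the cyclic classes, which are unions of sets $Y_i$. The eigenvalue $1$ of $P$ is simple and isolated.
\item The map $b\mapsto P_b$ is $C^q$ for every $q<p$, because $\tau\in L^q$.
\end{enumerate}

\begin{lemma}\label{lem:dolg}
For each $b_0>0$ there is $\delta>0$ such that, for $|b|\ge b_0$ and $n\ge0$,
$$
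\|P_b^n\|\ll\langle b\rangle\exp\big(-\delta n/\log(2+|b|)\big).
$$
\end{lemma}

\begin{proof}
Put $\|v\|_b=\max\{|v|_\infty,|v|_\theta/(4C_1\langle b\rangle)\}$. By (P2), all powers of $P_b$ have norm at most $5/4$ for $\|\cdot\|_b$. Let $n=d\lceil A\log(2+|b|)\rceil$, with $A$ a large constant. It suffices to find $\delta_1>0$, independent of $b$, such that $\|P_b^{2n}v\|_b\le1-\delta_1$ whenever $\|v\|_b\le1$. The seminorm part is at most $1/2$ by (P2), so we estimate the sup norm.

The function $P_b^nv$ is the conditional expectation of $E=(e^{-ib\tau_n}v)\circ F^{-n}$ given the future. Fix a vertex $i$ and a future $\eta_0$ starting at $i$. There is a function $\Psi(\eta)$ of modulus one with $\int_{Y_i}|P_b^nv|\,d\nu=\int_{Y_i}E\Psi\,d\nu$. Moreover,
$$
E(\xi,\eta)=E(\xi,\eta_0)\,e^{-ib\Delta(\xi;\eta,\eta_0)}+O(\langle b\rangle\theta^n).
$$
Write $E(\xi,\eta_0)=\varrho(\xi)\Phi(\xi)$ with $0\le\varrho\le1$ and $|\Phi|=1$, and put
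$$
H(\xi,\eta)=\Phi(\xi)\Psi(\eta)e^{-ib\Delta(\xi;\eta,\eta_0)}.
$$
Since $1-\varrho\,{\rm Re}\,H\ge\frac14|1-H|^2$, we get
$$
\int_{Y_i}|P_b^nv|\,d\nu\le\nu(Y_i)-\frac14\int_{Y_i}|1-H|^2d\nu+O(\langle b\rangle\theta^n).
$$
Now $H(\xi,\eta)\overline{H(\xi,\eta')}\,\overline{H(\xi',\eta)}H(\xi',\eta')=e^{-ibD}$. So $|1-e^{-ibD}|$ is at most the sum of the values of $|1-H|$ at these four points, and (A1) gives
$$
\mathbb E\,|1-e^{-ibD}|^2\ll\int_{Y_i}|1-H|^2d\nu.
$$
By (A3), the left side is continuous in $b$, is positive for $b\ne0$, and tends to $2$ as $|b|\to\infty$. It is therefore bounded below for $|b|\ge b_0$. For $A$ large we obtain $\int_{Y_i}|P_b^nv|\,d\nu\le(1-2\delta_1)\nu(Y_i)$ for all $i$, with $\delta_1>0$ independent of $A$, $b$ and $v$. By (P3), for some $\theta_1<1$ and $A$ large,
$$
|P_b^{2n}v|\le P^n|P_b^nv|\le1-2\delta_1+O(\langle b\rangle\theta_1^n)\le1-\delta_1.
$$
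This proves the lemma.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:abstract}}
Extend $\phi(y,u)$ and $\psi(y,u)$ by zero to $u\notin[0,\tau(y))$. For $n\ge1$ and $t\in\R$ let
$$
J_n(t)=\frac1{\bar\tau}\int_Y\int_\R\phi(y,u)\,\psi(F^ny,u+t-\tau_n(y))\,du\,d\nu,\qquad J=\sum_{n\ge1}J_n.
$$
Thus $J_n(t)$ is the contribution of the orbits that return $n$ times to the base by time~$t$. We have $\sum_n|J_n|\le|\phi|_\infty|\psi|_\infty$, and $J$ vanishes for $t\le0$. We must show that $|J(t)|\ll t^{-p+\epsilon}$.

\head{Step 1 (Few returns).} For given $y$, the integrand vanishes unless $\tau_{n+1}(y)>t$, and it is supported on an interval of length at most $\min\{\tau(y),\tau(F^ny)\}$. If $\tau_{n+1}>t$, then $\tau\circ F^k>t/(n+1)$ for some $0\le k\le n$. Choose $k'\in\{0,n\}\setminus\{k\}$. By (A2), $\tau\circ F^k$ and $\tau\circ F^{k'}$ are comparable to functions of the distinct coordinates $y_k$ and $y_{k'}$. So (A1) and (A4) give
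\begin{equation}\label{eq:few}
|J_n(t)|\ll\sum_{k=0}^n\int\tau\circ F^{k'}\,1_{\{\tau\circ F^k>t/(n+1)\}}\,d\nu\ll n^{p+1}\langle t\rangle^{-p}.
\end{equation}

\head{Step 2 (Smoothing and truncation).} We use the transform $\wh k(b)=\int e^{-ibt}k(t)\,dt$. Let $\chi=\wh k$ be a smooth function, equal to $1$ near $0$ and supported in a small subinterval of $[-1,1]$. Put $k_B(t)=Bk(Bt)$. Fix a large $t$, and let
$$
B=t^{p/\alpha},\qquad m=\lceil(\log t)^3\rceil,
$$
where $\alpha$ is the exponent of $\psi$. Since $\mu(N_u\setminus N_{u'})\le(u'-u)/\bar\tau$ for $0\le u\le u'$, the function $J$ is $\alpha$-H\"older on $\R$. Hence $J(t)=(k_B*J)(t)+O(t^{-p})$.

Choose one past for each vertex. Let $y^{(m)}$ be obtained from $y$ by replacing $(y_n)_{n<-m}$ with the chosen past. Replace $\phi(y,u)$ by $\phi(y^{(m)},u)$ minus its mean, and do the same for $\psi$. This changes $k_B*J$ by $O(\theta^m)$, which is negligible. From now on $\phi$, $\psi$ and $J_n$ denote the modified functions. They satisfy \eqref{eq:few} uniformly in $m$, and
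\begin{equation}\label{eq:trunc}
|\phi(y,u)-\phi(y',u)|\ll\theta^n\quad\text{if $y_l=y'_l$ for $-m\le l\le n$,}
\end{equation}
for $0\le u<\min\{\tau(y),\tau(y')\}$. Decompose
\begin{equation}\label{eq:split}
k_B*J=\sum_{n\le m}k_B*J_n+\sum_{n>m}(k_B-k)*J_n+k*\sum_{n>m}J_n.
\end{equation}
By \eqref{eq:few}, the terms with $n\le2m$ in the first two sums contribute $O(m^{p+2}t^{-p})$ at $t$.

\head{Step 3 (Fourier transforms).} For $\zeta\in C^1(\R)$ let
$$
v[\zeta](y)=\int_0^{\tau(y)}\zeta(\tau(y)-u)\phi(y,u)\,du,\qquad V[\zeta]=P^{m+1}(v[\zeta]\circ F^m).
$$
This makes sense because $v[\zeta]\circ F^m$ depends only on the future. Put
$$
V_b=V[u\mapsto e^{-ibu}],\qquad W_b(y)=\int e^{-ibu}\psi(F^my,u-\tau_m(y))\,du.
$$
In the definition of $J_n$, replace $y$ by $F^my$. Using the identity $\tau_{n-1}\circ F^{m+1}=\tau_{n-m-1}\circ F^{m+1}+\tau_m\circ F^n$, we find
\begin{equation}\label{eq:FT}
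\wh J_n(b)=\frac1{\bar\tau}\int P_b^{n-m-1}V_b\cdot W_b\,d\nu\qquad(n>m).
\end{equation}
Since $\phi$ and $\psi$ have mean zero, $\int V_0\,d\nu=\int W_0\,d\nu=0$.

Let $\zeta^*(u)=\sup_{|u'-u|\le C}(|\zeta|+|\zeta'|)(u')$, with $C$ as in (A2). By (A2) and \eqref{eq:trunc}, $|v[\zeta](y)|\ll\int_0^{\tau(y)}\zeta^*$, and $|v[\zeta](y)-v[\zeta](y')|\ll\theta^n\int_0^{\tau(y)}\zeta^*$ for $y,y'$ as in \eqref{eq:trunc}. Summing over inverse branches with (P1) gives, uniformly in $m$,
\begin{equation}\label{eq:V}
\|V[\zeta]\|\ll\int_0^\infty\zeta^*(u)\,\nu(\tau>u)\,du.
\end{equation}
In particular $\|V_b\|\ll\langle b\rangle$. Also $|W_b|_1\ll1$, and
\begin{equation}\label{eq:W}
\big|\psi(F^m\cdot,u-\tau_m)\big|_1\ll1_{\{u\ge0\}}\,\nu(\tau_{m+1}>u)\ll m^{p+1}\langle u\rangle^{-p}.
\end{equation}

\head{Step 4 (High frequencies).} The transform of $k_B-k$ is bounded and is supported in $b_0\le|b|\le B$, for a fixed $b_0>0$. By \eqref{eq:FT} and Lemma~\ref{lem:dolg},
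$$
\sum_{n>2m}|(k_B-k)*J_n|\ll B^3\sum_{n\ge m}e^{-\delta n/\log(2+B)}\ll t^{-p},
$$
because $m/\log B\approx(\log t)^2$.

\head{Step 5 (Low frequencies).} It remains to bound the last term of \eqref{eq:split}. For $q\ge1$, let $\cR_q$ be the class of Fourier transforms of functions that are $O(\langle u\rangle^{-q+\epsilon})$ for every $\epsilon>0$. For $q>1$ we allow values in a Banach space. For $q=1$ we only need scalar functions, and the transform is taken in $L^2$. The following facts are elementary.
\begin{enumerate}[$\circ$]
\item $\cR_q$ is closed under bounded bilinear products, by estimating the convolution.
\item A compactly supported function that is $C^{q'}$ for all $q'<q$ lies in $\cR_q$.
\item If $A\in\cR_p$ is scalar, then $A'\in\cR_{p-1}$. If also $A(0)=0$, then $A(b)/b\in\cR_{p-1}$, because the inverse transform of $A$ has integral zero.
\end{enumerate}
In what follows, all functions of $b$ are multiplied by a smooth cutoff equal to $1$ near the support of $\chi$. Applying \eqref{eq:V} to the translates of a Schwartz function shows that $V_b\in\cR_p$, uniformly in $m$. By \eqref{eq:W}, $W_b\in\cR_p$ with values in $L^1$ and with constants $O(m^{p+1})$.

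By (P3) and (P4), for small $b$ the operator $P_b$ has a simple eigenvalue $\lambda(b)$ near $1$, with eigenprojection $v\mapsto e_b^*(v)e_b$. Here $e_0=1$, $e_0^*(v)=\int v\,d\nu$, $\lambda(0)=1$, $\lambda'(0)=-i\bar\tau$ and $|\lambda|\le1$. For small $b\ne0$,
$$
(1-P_b)^{-1}v=\frac{e_b^*(v)e_b}{1-\lambda(b)}+Q_bv,
$$
and $\lambda$, $e_b$, $e_b^*$, $Q_b$ are $C^q$ near $0$ for all $q<p$. Put $A_1(b)=e_b^*(V_b)$ and $A_2(b)=\int e_bW_b\,d\nu$. Both lie in $\cR_p$ and vanish at $0$, so $|A_1A_2|\ll m^{p+1}|b|$.

Multiply \eqref{eq:FT} by $\chi(b)z^{n-m-1}$, sum over $n>m$, invert the transform, and let $z\uparrow1$. Since $|1-z\lambda|^2\ge z|1-\lambda|^2$, dominated convergence shows that $\bar\tau\,k*\sum_{n>m}J_n$ is the inverse transform of
$$
H(b)+\chi(b)\int Q_bV_b\cdot W_b\,d\nu,\qquad H=\frac{\chi A_1A_2}{1-\lambda}.
$$
The second term lies in $\cR_p$. The function $\gamma=b/(1-\lambda)$ is $C^q$ for all $q<p-1$. The function $H$ is continuous, and
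$$
H'=\chi\gamma\Big(A_1'\frac{A_2}b+\frac{A_1}bA_2'\Big)+(b\chi'\gamma+\chi\lambda'\gamma^2)\frac{A_1}b\frac{A_2}b\in\cR_{p-1}.
$$
Hence $H\in\cR_p$. All these bounds are linear in $W$, so the last term of \eqref{eq:split} is $O(m^{p+1}t^{-p+\epsilon})$ at $t$. As $m$ is a power of $\log t$, the theorem follows. \qed

\section{Passages near a cylinder}\label{sec:neck}

We return to a surface $S$ with a $C^4$ metric.

\subsection{The area between a geodesic and its translate}

\begin{lemma}\label{lem:area}
Let $c$ be a geodesic of $\wt S$, let $h\in\Gamma\setminus\{1\}$, and let $z(t)$ be the signed distance from $c(t)$ to the geodesic $hc$. If $d(c(t),hc(t))\le D$ for all $t$ in a compact interval $I$, then
$$
\int_I|z|\le CD\Big(1+\sup_I|z|\Big),
$$
where $C$ depends only on $S$.
\end{lemma}

\begin{proof}
Use Fermi coordinates along an axis of $h$, so that $h(s,y)=(s+\ell,y)$. Here $\ell\le D$, and $\ell$ is at least the systole of $S$. Write $c(t)=(s(t),y(t))$. Applying (H1) to the segment from $c(t)$ to $h^nc(t)$, with $n=\lceil R/\ell\rceil$, gives $|y(t)|\le R+nD\ll D$ on $I$. By (H2), $|y|\le R$ on an interval $I'$ obtained by removing a length $O(D)$ from each end of $I$.

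Put $D'=D+2R$, and suppose that $[t-D',t+D']\subset I'$. Then $|s(t\pm D')-s(t)|\ge D\ge\ell$. Since $s$ is monotone, there is $t^*$ with $|t^*-t|\le D'$ and $s(t^*)=s(t)-\ell$. Then $hc(t^*)=(s(t),y(t^*))$, so
$$
|z(t)|\le|y(t)-y(t^*)|\le\int_{t-D'}^{t+D'}|y'|.
$$
By convexity of $|y|$, we have $\int_{I'}|y'|\le2R$. So these values of $t$ contribute at most $4RD'\ll D$ to $\int_I|z|$. The remaining values form a set of length $O(D)$.
\end{proof}

\begin{lemma}\label{lem:neck}
Let $\cC$ be a cylinder and $U=U_\cC(\ve)$, with $\ve$ small. There is $C>0$ such that, if $x\in\partial U$ and $g_{[0,T]}x\subset\overline U$, then
$$
\int_0^Tj_x(t)\,dt\le C.
$$
\end{lemma}

\begin{proof}
Lift the geodesic of $x$ to a geodesic $c$ that starts near the strip of $\cC$. Let $h$ be the generator associated with $\cC$, and let $z$ be as in Lemma~\ref{lem:area}. On $[0,T]$ the distance $d(c(t),hc(t))$ is uniformly bounded, and hence so is $|z|$. By Lemma~\ref{lem:area}, $\int_0^T|z|\ll1$.

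We claim that $|z(0)|$ is bounded below once $T$ exceeds some $T_0$. Otherwise, by compactness, there is $x\in\partial U$ whose forward orbit stays in $\overline U$ and for which $z(0)=0$. Then $|z|$ is convex and bounded on $[0,\infty)$, so it vanishes. Thus $c$ is an axis of $h$ and $x\in\cC$, a contradiction.

For $T\ge T_0$ we conclude by Lemma~\ref{lem:two} and \eqref{eq:jf}. For $T\le T_0$ we use $j_x\le1$.
\end{proof}

The next statement is closely related to Ruggiero's theorem on the area of ideal triangles with a flat side \cite{Rug}.

\begin{corollary}\label{cor:open}
Every cylinder is open in $\Deg$. In particular, if all flat geodesics are closed, then there are finitely many cylinders.
\end{corollary}

\begin{proof}
Suppose that $x_n\in\Deg\setminus\cC$ accumulate on $\cC$. Their orbits leave $U_\cC(\ve)$. After passing to a subsequence and reversing orientations if necessary, they do so in negative time. This gives vectors of $\Deg\cap\partial U_\cC(\ve)$ that remain in the closure of $U_\cC(\ve)$ for arbitrarily long times. For these vectors $j\equiv1$, contradicting Lemma~\ref{lem:neck}. The second statement follows from compactness of $\Deg$.
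\end{proof}

\subsection{Regularity of horocycles}
For the rest of this section, assume that all flat geodesics are closed. For small $\ve$, let $U(\ve)$ be the union of the sets $U_\cC(\ve)$; their closures are disjoint.

\begin{proposition}\label{prop:Lip}
The functions $k_\pm$ are positive and locally Lipschitz on $\Reg$.
\end{proposition}

\begin{proof}
It suffices to consider $k_-$. Suppose that $x\in\Reg$ and $k_-(x)=0$. Then $j_x\equiv1$, so $\kappa$ vanishes along the forward ray of $x$, and the forward orbit converges to $\Deg$. Choose $\ve$ with $x\notin U(\ve)$. Lemma~\ref{lem:neck}, applied at the last time at which the orbit is outside $U(\ve)$, gives a contradiction. So $k_->0$ on $\Reg$.

Fix $U=U(\ve)$. We claim that
\begin{equation}\label{eq:intj}
\sup_{x\notin U}\int_0^\infty j_x(t)\,dt<\infty.
\end{equation}
By compactness, $j_x(1)\le\theta<1$ for $x\notin U$. Given $x\notin U$, put $t_0=0$, and let $t_{n+1}\le\infty$ be the first time $t\ge t_n+1$ with $g_tx\notin U$. Then $j_x(t_n)\le\theta^n$ whenever $t_n<\infty$. If $t_{n+1}>t_n+1$, then the orbit enters $U$ during $[t_n,t_n+1]$ and stays there until $t_{n+1}$. So $\int_{t_n}^{t_{n+1}}j_x\ll\theta^n$ by Lemma~\ref{lem:neck}, and \eqref{eq:intj} follows.

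Let $j_T=j-j(T)f/f(T)$ be the Jacobi solution with $j_T(0)=1$ and $j_T(T)=0$, and put $k_T(x)=-j_T'(0)$. Then $k_T$ is $C^1$, $|k_T-k_-|\le1/T$, and $0\le j_T\le j$ on $[0,T]$. Let $W\in T_xM$ be a unit vector, with Jacobi field $J(t)=d(\pi g_t)W$. Differentiating the Jacobi equation and integrating against $j_T$ gives
$$
dk_T(W)=\int_0^Td\kappa(J(t))\,j_T(t)^2\,dt.
$$
The tangential part of $J$ is constant, and its normal part is a combination of $j$ and $f$ with bounded coefficients. So $|J|\ll1+f$. By \eqref{eq:jf} and Lemma~\ref{lem:hardy} with $\zeta=j$,
$$
|dk_T(W)|\ll\int_0^T\sqrt\kappa\,(1+f)j^2\ll\int_0^Tj+\int_0^Tj\sqrt\kappa\,\frac f{f'}\le2\int_0^Tj.
$$
By \eqref{eq:intj} this is bounded on $M\setminus U$, uniformly in $T$. As $\ve$ is arbitrary, the proposition follows.
\end{proof}

\subsection{Local product structure}
Let $x_0\in T^1\wt S$ be the lift of a vector in $\Reg$, with footpoint $p$. Identify a point $\eta$ near $x_0^+$ with the angle from $x_0$ to the vector at $p$ that points to $\eta$. Identify a point $\xi$ near $x_0^-$ with the angle from $x_0$ to the vector at $p$ that comes from $\xi$. Normalize the Busemann functions to vanish at $p$. Let $x(\xi,\eta)$ be the vector with endpoints $(\xi,\eta)$ whose footpoint lies on $\{b_\eta=0\}$, and let $B(\xi,\eta)$ be the value of $b_\xi$ at that footpoint. Then
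\begin{equation}\label{eq:horo}
\xi'\mapsto x(\xi',\eta)\qquad\text{and}\qquad\eta'\mapsto g_{B(\xi,\eta)-B(\xi,\eta')}\,x(\xi,\eta')
\end{equation}
parametrize the stable and unstable horocycles of $x(\xi,\eta)$. Part (3) below is a formula of Otal \cite{Otal} in negative curvature.

\begin{lemma}\label{lem:product}
The following hold for some $\ve_0>0$, uniformly for $x_0$ over a compact subset of $\Reg$.
\begin{enumerate}[{\rm (1)}]
\item The map $(\xi,\eta,t)\mapsto g_tx(\xi,\eta)$ is a bi-Lipschitz map from $[-\ve_0,\ve_0]^3$ onto a neighborhood of $x_0$, and $B$ is Lipschitz.
\item For $\ve\le\ve_0$, we have $dL=e^{O(\ve)}(k_++k_-)(x_0)^{-1}\,d\xi\,d\eta$ on $[-\ve,\ve]^2$.
\item $|B(\xi,\eta)-B(\xi,\eta')-B(\xi',\eta)+B(\xi',\eta')|=L([\xi,\xi']\times[\eta,\eta'])$ on $[-\ve_0,\ve_0]^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take Fermi coordinates along the geodesic of $x_0$, and work on the transversal $\{s=0\}$ with coordinates $(y,\vt)$. There $L$ is the flux measure $\cos\vt\,dy\,d\vt$. Along the curve of vectors that point to $\eta$ we have $db_\eta=-\sin\vt\,dy$. Along the curve of vectors that come from $\xi$ we have $db_\xi=\sin\vt\,dy$. Differentiating once more shows that these curves solve, respectively,
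$$
\frac{d\vt}{dy}=-k_-\cos\vt\qquad\text{and}\qquad\frac{d\vt}{dy}=k_+\cos\vt.
$$
By Proposition~\ref{prop:Lip}, the solutions depend in a Lipschitz way on initial conditions. The coordinates $\eta$ and $\xi$ of a point $(y,\vt)$ are the values at $y=0$ of the two solutions through it. For example,
$$
\eta=\vt+k_-(x_0)y+\int_0^y\big(k_-\cos\vt-k_-(x_0)\big)\,dy',
$$
where the integral is taken along the first solution. On a square of size $O(\ve)$, the integrand is $O(\ve)$ and is Lipschitz in the initial condition. So on this square the map $(y,\vt)\mapsto(\xi,\eta)$ differs from the invertible linear map
$$
(y,\vt)\mapsto(\vt-k_+(x_0)y,\ \vt+k_-(x_0)y)
$$
by a map with Lipschitz constant $O(\ve)$. It is therefore the composition of this linear map with a $(1+O(\ve))$-bi-Lipschitz map. This proves (2).

The values of $b_\eta$ and $b_\xi$ at the footpoint of $(y,\vt)$ are the integrals of $\mp\sin\vt\,dy$ along the two solutions, so they are Lipschitz in $(y,\vt)$. The first is the flow time from $(y,\vt)$ to $x(\xi,\eta)$, and their sum is $B(\xi,\eta)$. This proves (1). It also shows that the alternating sum in (3) is $\pm\oint\sin\vt\,dy$, taken around the quadrilateral bounded by the curves of $\xi,\eta',\xi',\eta$. Green's theorem gives (3).
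\end{proof}

\section{Flat geodesics are closed}\label{sec:closed}

In this section the metric is $C^\infty$. Let $X$ be the geodesic vector field, and let $H$ be the horizontal unit vector field orthogonal to it. Norms are those of $L^2(\mu)$. The next inequality comes from summing the chain of Fourier estimates used in \cite{GK,Lef,RRW}.

\begin{lemma}\label{lem:GK}
Let $u:M\to\R$ be Lipschitz, and let $u_0:S\to\R$ be its average over the fibers. Then $\|\nabla u_0\|^2\le4\|Xu\|\,(\|Xu\|+\|Hu\|)$.
\end{lemma}

\begin{proof}
By approximation in the Sobolev space $H^1$ we may assume that $u$ is smooth. Let $u=\sum u_n$ be its Fourier series in the fibers. The operators $\eta_\pm=\frac12(X\mp iH)$ shift the degree by $\pm1$, and the Guillemin--Kazhdan identity \cite{GK} states that
$$
\|\eta_+u_n\|^2=\|\eta_-u_n\|^2-\frac n2\int K|u_n|^2\,d\mu.
$$
Put $a_n=\|\eta_+u_n\|$. Since $K\le0$, we have $\|\eta_-u_n\|\le a_n$ for $n\ge0$. From $(Xu)_{n+1}=\eta_+u_n+\eta_-u_{n+2}$ we get $a_n-a_{n+2}\le\|(Xu)_{n+1}\|$. Multiply by $a_n+a_{n+2}$ and sum over even $n\ge0$. By Cauchy--Schwarz, $a_0^2\le2\|Xu\|\,\|\eta_+u\|$. Finally, $a_0^2=\frac14\|\nabla u_0\|^2$.
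\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:closed}]
By Corollary~\ref{cor:open}, it suffices to show that all flat geodesics are closed. By the same corollary, the nonperiodic vectors of $\Deg$ form a compact invariant set. Suppose that this set is nonempty, and let $\Lambda$ be a minimal subset. Let $\mathcal G$ be the family of all lifts to $\wt S$ of geodesics in $\Lambda$. For $c\in\mathcal G$, let $y_c$ be the signed distance to $c$.

\head{Step 1 (Curvature vanishes to infinite order).} Let $c\in\mathcal G$. Its orbit is recurrent and not periodic, so $c$ is a limit of geodesics $c_n\in\mathcal G$ different from $c$. Each $c_n$ meets $c$ at most once. Pass to a subsequence along which the intersection points converge, escape to infinity, or do not exist. Then, in Fermi coordinates along $c$ and for all $s$ with at most one exception, the function $y\mapsto\kappa(s,y)$ has nonzero zeros that tend to $0$. So all its derivatives vanish at $y=0$, and by continuity this holds for every $s$. By Taylor's theorem and \eqref{eq:hess}, uniformly in $c\in\mathcal G$,
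\begin{equation}\label{eq:flat}
\|\nabla^2y_c\|\le|y_c|^{30}\quad\text{where $|y_c|$ is small.}
\end{equation}

\head{Step 2 (Upper bound).} For small $\delta>0$, define on $T^1\wt S$
$$
u(x)=\sup_{c\in\mathcal G}\Big(1-\max\Big\{\frac{|y_c(\pi x)|}\delta,\frac{|dy_c(x)|}{\delta^{11}}\Big\}\Big)_+.
$$
This function is $\Gamma$-invariant, so it descends to $M$. On the support of the term indexed by $c$, we have $|Xy_c|\le\delta^{11}$ and $|Hy_c|\le1$. There the derivatives of $dy_c(x)$ along $X$ and $H$ are at most $\delta^{30}$ by \eqref{eq:flat}, and its vertical derivative is at most $1$. Lipschitz bounds along the orbits of a vector field pass to suprema. Hence $u$ is Lipschitz, with $|Xu|\le\delta^{10}$ and $|Hu|\le\delta^{-1}$ almost everywhere.

Fix a closed disc in $S$ on which $K<0$. For small $\delta$, the average $u_0$ vanishes on it. The Poincar\'e inequality and Lemma~\ref{lem:GK} give
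\begin{equation}\label{eq:upper}
\int u\,d\mu\le\|u_0\|\ll\|\nabla u_0\|\ll\delta^{9/2}.
\end{equation}

\head{Step 3 (Lower bound).} Fix $c\in\mathcal G$. In Fermi coordinates along $c$, consider the box
$$
Q=\{0\le s\le\delta^{-8},\ |y|\le\tfrac12\delta,\ |\vt|\le\tfrac12\delta^{11}\}.
$$
It has volume at least $\delta^4$, and $u\ge\frac12$ on it. We claim that $Q$ projects injectively to $M$ for small $\delta$. Then $\int u\,d\mu\gg\delta^4$, which contradicts \eqref{eq:upper} and proves the theorem.

Suppose that $x\in Q\cap hQ$ with $h\in\Gamma\setminus\{1\}$. Let $t_0,t_1\in[0,\delta^{-8}]$ be the $s$-coordinates of $x$ relative to $c$ and to $hc$, and put $z(t)=y_{hc}(c(t))$. Then $|z(t_0)|\le\delta$. The parallel transport of $x$ along the perpendicular to $c(t_0)$ makes an angle at most $\frac12\delta^{11}$ with $c'(t_0)$. Together with \eqref{eq:flat}, this gives $|z'(t_0)|\le2\delta^{11}$.

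The function $z$ is unbounded. Otherwise $h$ would fix the endpoints of $c$, so $c$ would be an axis of $h$ and would project to a closed geodesic. Let $I$ be a shortest interval with one endpoint at $t_0$ and with $|z|=2\delta$ at the other. On $I$ we have $|z''|\le(2\delta)^{30}$ and $\int_I|z'|\le4\delta$. So $(z')^2$ varies by $O(\delta^{31})$ on $I$, and $|z'|\le3\delta^{11}$. It thus takes time at least $\frac13\delta^{-10}$ for $|z|$ to go from $\delta$ to $2\delta$, and
$$
\int_I|z|\ge\tfrac13\delta^{-9}.
$$
On the other hand, let $s(t)$ be the $s$-coordinate of $c(t)$ relative to $hc$. It is increasing, because $c'(t_0)$ is close to $(hc)'(t_1)$. We have $|s(t_0)-t_1|\le\delta$, and $|s(t)-s(t_0)-(t-t_0)|\le4\delta$ on $I$ by the triangle inequality. Hence $d(c(t),hc(t))\le2\delta^{-8}$ on $I$. Lemma~\ref{lem:area} now gives $\int_I|z|\ll\delta^{-8}$. This is impossible for small $\delta$, and the claim follows.
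\end{proof}

\section{A cross-section that satisfies the axioms}\label{sec:section}

From now on the metric is $C^4$ and all flat geodesics are closed. By Theorem~\ref{thm:closed}, this covers both cases of Theorem~\ref{thm:main}. Since $\Deg$ is a finite union of cylinders, $\mu(\Deg)=0$, and $\mu$ is ergodic by \cite{Pesin}.

\subsection{Construction of the cross-section}
Choose a hyperbolic metric on $S$, with geodesic flow $g^0_t$. Its circle at infinity is identified equivariantly with that of $\wt S$. The measure $L\times dt$ then defines a finite $g_t^0$-invariant measure, which is ergodic and has full support.

\head{Step 1 (Coding).} We use the Markov coding of $g_t^0$ from \cite{Bowen,Ratner}; see also \cite{BR}. It consists of finitely many small rectangles $R_i$ in transversal discs, an irreducible subshift of finite type $(\Sigma,\sigma)$, and a continuous map $\omega\mapsto\pi_0(\omega)\in R_{\omega_0}$, with the following properties.
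\begin{enumerate}[$\circ$]
\item $\pi_0$ extends to a finite-to-one semiconjugacy from a suspension of $\sigma$, with a small continuous positive roof, onto $g_t^0$.
\item Sequences that agree for $n\ge0$ (resp.\ $n\le0$) are sent to the same local weak stable (resp.\ unstable) leaf. The image of each cylinder set has interior in its disc.
\item The semiconjugacy is one-to-one over an invariant set that has full measure for every ergodic measure of full support.
\end{enumerate}
Lift each rectangle to the universal cover, and let $(\xi(\omega),\eta(\omega))\in\partial^2$ be the endpoints of the lift of $\pi_0(\omega)$. Then $\xi$ depends only on $(\omega_n)_{n\le0}$ and $\eta$ only on $(\omega_n)_{n\ge0}$. There is $h(\omega)\in\Gamma$, depending only on $\omega_0\omega_1$, such that $(\xi,\eta)(\omega)=h(\omega)\cdot(\xi,\eta)(\sigma\omega)$. The set $Z$ of sequences with $(\xi,\eta)\in\mathcal D$ codes finitely many closed orbits, so it is finite.

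\head{Step 2 (Transfer to $g_t$).} The function $\varphi^*(\omega)=-b_{\eta(\omega)}(h(\omega)o)$ is continuous and depends only on $(\omega_n)_{n\ge0}$. Its Birkhoff sums are
$$
\varphi_n^*(\omega)=-b_{\eta(\omega)}\big(h(\omega)\cdots h(\sigma^{n-1}\omega)o\big).
$$
They tend to $+\infty$ uniformly, because these orbit points form a uniform quasigeodesic that converges to $\eta(\omega)$. Fix $N$ with $\varphi:=\varphi_N^*/N>0$. Then $\varphi=\varphi^*+v\circ\sigma-v$, where $v=\frac1N\sum_{n<N}\varphi_n^*$. For $\omega\notin Z$, let $\Pi(\omega)$ be the vector with coordinates $(\xi(\omega),\eta(\omega),v(\omega))$ in \eqref{eq:hopf}. The map $\Pi$ is continuous on $\Sigma\setminus Z$, and
$$
g_{\varphi(\omega)}\Pi(\omega)=h(\omega)\Pi(\sigma\omega).
$$
Almost every orbit of $g_t$ is nonperiodic and is coded by exactly one orbit of $\sigma$. So $\Pi$ identifies $g_t$, modulo null sets, with the suspension of $\sigma$ under $\varphi$. The Liouville volume corresponds to $\nu_\Sigma\times du$ for a finite $\sigma$-invariant measure $\nu_\Sigma$. Computing the volume of a short flow box gives
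\begin{equation}\label{eq:nu}
\nu_\Sigma(A)=L\big((\xi,\eta)(A)\big)
\end{equation}
for every Borel set $A$ on which $\omega_0$ is constant. In particular, cylinder sets have positive measure.

\head{Step 3 (Inducing).} Choose $k\ge1$ so that the points of $Z$ have distinct blocks $\omega_{-k}\cdots\omega_{k-1}$. Let $\Sigma'$ be the set of sequences whose block $\omega_{-k}\cdots\omega_k$ is not that of a point of $Z$. By the choice of $k$, an orbit segment that avoids $\Sigma'$ follows a single orbit of $Z$. The set $\Pi(\Sigma')$ is compact and lies over $\Reg$.

Fix a large $m\ge k$, and partition $\Sigma'$ according to the block $\omega_{-m}\cdots\omega_m$. These blocks are the vertices of our graph. The edges are the admissible words $\omega_{-m}\cdots\omega_{n+m}$ for which $n$ is the first return time to $\Sigma'$. The graph is strongly connected. Its path space $Y$ is the set of points of $\Sigma'$ that return infinitely often in both time directions, and $F$ is the first return map. Let $\nu$ be the normalized restriction of $\nu_\Sigma$ to $Y$. The endpoint $\xi$ depends only on the past of $y\in Y$, and the endpoint $\eta$ only on its future.

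For each vertex $i$ choose $x_i\in\Pi(Y_i)$. For $y\in Y_i$, put $x(y)=x(\xi(y),\eta(y))$, using the chart of Lemma~\ref{lem:product} centered at $x_i$. If $m$ is large, then the sets $x(Y_i)$ have small diameter and lie over a fixed compact subset of $\Reg$, and $x(y)$ differs from $\Pi(y)$ by a flow time less than $\frac13\min\varphi$. Hence
\begin{equation}\label{eq:return}
g_{\tau(y)}x(y)=h_{y_0}\,x(Fy),
\end{equation}
where $\tau\ge\frac13\min\varphi$ and $h_{y_0}\in\Gamma$ depends only on the edge $y_0$. The map $(y,u)\mapsto g_ux(y)$ is an isomorphism from $Y^\tau$ to $(M,\mu)$.

\subsection{Verification of the axioms}

\begin{proposition}\label{prop:axioms}
For a suitable $\theta$, the system $(Y,F,\nu,\tau)$ satisfies {\rm (A1)--(A3)}. Any given pair of H\"older functions on $M$ is regular, after increasing $\theta$.
\end{proposition}

\begin{proof}
Suppose that $y,y'\in Y_i$ have the same future. Then $x(y)$ and $x(y')$ are joined by a stable horocyclic arc, whose length we call $d^s(y,y')$. The same is true of $x(Fy)$ and $x(Fy')$, so $\tau(y)=\tau(y')$ by \eqref{eq:return}.

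Suppose instead that $y,y'$ have the same past. Write $\xi$ for their common backward endpoint and $\eta,\eta'$ for their forward endpoints, and put $t(y,y')=B(\xi,\eta)-B(\xi,\eta')$. Then $x(y)$ and $g_{t(y,y')}x(y')$ are joined by an unstable horocyclic arc, whose length we call $d^u(y,y')$.

By \eqref{eq:horo} and Lemma~\ref{lem:product}(1), all these arcs have bounded length and lie over a compact subset of $\Reg$, and $|t(y,y')|\ll d^u(y,y')$. Since $k_\pm>0$ on $\Reg$ and $\inf\tau>0$, equation \eqref{eq:return} gives $\theta<1$ such that
$$
d^s(Fy,Fy')\le\theta\,d^s(y,y'),\qquad d^u(F^{-1}y,F^{-1}y')\le\theta\,d^u(y,y').
$$
Now let $y,y'\in Y_i$ satisfy $y_l=y'_l$ for $-n\le l<n$. Let $y''$ have the past of $y$ and the future of $y'$. Then
\begin{equation}\label{eq:contract}
d^u(y,y'')+d^s(y'',y')\ll\theta^n,\qquad\text{and so}\qquad d(x(y),x(y'))\ll\theta^n.
\end{equation}

\head{Verification of (A1).} By invariance we may place the time origin in the middle of $w$. By \eqref{eq:contract}, the set $x([w])$ has diameter $O(\theta^{|w|/2})$. This diameter is also small, by the choice of $m$. The images of $[w]$, $[w_1w]$, $[ww_2]$, $[w_1ww_2]$ in $\partial^2$ have the form $A\times A'$, $A_1\times A'$, $A\times A_2'$, $A_1\times A_2'$. By Lemma~\ref{lem:product}(2), centered at a point of $x([w])$, the measure $L$ on $A\times A'$ is a product measure up to a factor $\exp O(\theta^{|w|/2})$. So \eqref{eq:nu} gives (A1), with $\theta^{1/2}$ in place of $\theta$.

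\head{Verification of (A2).} Since $\tau$ depends only on the future, we may assume that $y,y'$ have the same past. If $y_0=y_0'$, then $Fy$ and $Fy'$ also have the same past. The flow preserves the unstable horocycle foliation, so \eqref{eq:return} gives
\begin{equation}\label{eq:cob}
\tau(y)-\tau(y')=t(Fy,Fy')-t(y,y').
\end{equation}
If $y_l=y_l'$ for $0\le l\le n$, then both terms on the right are $O(\theta^n)$.

\head{Verification of (A3).} Summing \eqref{eq:cob} along backward orbits gives $\Delta=B(\xi,\eta)-B(\xi,\eta')$. By Lemma~\ref{lem:product}(3), $|D|=L([\xi,\xi']\times[\eta,\eta'])$. By \eqref{eq:nu} and Lemma~\ref{lem:product}(2), the four coordinates $\xi,\xi',\eta,\eta'$ have absolutely continuous laws. For fixed $\xi\ne\xi'$ and $\eta$, the map $\eta'\mapsto|D|$ is bi-Lipschitz on each side of $\eta$. Fubini's theorem gives (A3).

\head{Regularity of observables.} Let $y_l=y_l'$ for $|l|\le n$, and let $y''$ be as above. Stable arcs do not expand and unstable arcs do not contract. So, for $0\le u\le\tau(y)$,
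$$
d(g_ux(y),g_ux(y'))\ll d^u(Fy,Fy'')+|t(y,y'')|+d^s(y'',y')\ll\theta^n.
$$
Hence an $\alpha$-H\"older function is regular, with $\theta^\alpha$ in place of $\theta$. Increasing $\theta$ preserves the axioms.
\end{proof}

The last axiom follows by comparing the sets $N_t$ and $U_t$.

\begin{lemma}\label{lem:tails}
Let $U\subset U(\ve)$ be an open neighborhood of $\Deg$, with $\ve$ small. If $\mu(U_t)\ll t^{-a}$, then $\nu(\tau>t)\ll t^{-a-1}$ and $\mu(U_t\,\triangle\,N_t)\ll t^{-a-1}$.
\end{lemma}

\begin{proof}
For large $T$, the following hold outside an invariant null set.
\begin{enumerate}[$\circ$]
\item If $g_{[-T,T]}x\subset U$, then $x$ is not in the cross-section. Indeed, the cross-section has compact closure in $\Reg$, and every full orbit in $\overline U$ lies in $\Deg$.
\item If $g_{(-T,T]}x$ misses the cross-section, then $x\in U$. Indeed, write $x=g_u\Pi(\omega)$ with $0\le u<\varphi(\omega)$. Then $\omega$ is close to $Z$. So the coordinates \eqref{eq:hopf} of $x$ lie in a fixed compact set and are close to $\mathcal D\times\R$. By properness, $x$ is close to $\Deg$.
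\end{enumerate}
Therefore both $U_t$ and $N_t$ contain $g_TN_{t+2T}$ and are contained in $g_{-T}N_{t-2T}$. Since $\mu(N_t)=\bar\tau^{-1}\int_t^\infty\nu(\tau>u)\,du$, we get
$$
t\,\nu(\tau>2t)\ll\mu(N_t)\le\mu(U_{t-2T})\ll t^{-a}.
$$
Then $\mu(U_t\,\triangle\,N_t)\le\mu(N_{t-2T})-\mu(N_{t+2T})\ll\nu(\tau>t-2T)\ll t^{-a-1}$.
\end{proof}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:asymp}}\label{sec:proofs}

On each $U_\cC(\ve)$ we use Fermi coordinates, in which $d\mu=G\,ds\,dy\,d\vt/(2\pi|S|)$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix a cylinder and a point $(s,y)$. Let $(s_t,y_t,\vt_t)$ be the orbit of $(s,y,\vt)$ in $T^1\wt S$, for $|\vt|<\pi/2$. Then $\partial y_t/\partial\vt=f(t)\cos\vt_t>0$, so $\vt\mapsto y_t$ is injective. If the orbit stays in $U_\cC(\ve)$ up to time $t$, then this derivative is at least $t\cos\ve$, and $y_t$ lies in an interval of length $w+2\ve$. The set of such $\vt$ therefore has measure at most $(w+2\ve)/(t\cos\ve)$. Integrating in $(s,y)$ gives
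\begin{equation}\label{eq:Ut}
\mu\big(U(\ve)_t\big)\le\frac1{2\pi|S|\,t}\Big(\sum_\cC\ell w^2+O(\ve)\Big).
\end{equation}
This proves the first assertion for every $U\subset U(\ve)$.

Now let $\mu(U_t)\ll t^{-a}$ with $a\ge1$. By Proposition~\ref{prop:axioms} and Lemma~\ref{lem:tails}, Theorem~\ref{thm:abstract} applies to $\phi_0,\psi_0$ with $p=a+1$. By Lemma~\ref{lem:tails} again, we may replace $N_t$ by $U_t$ in its conclusion. This is \eqref{eq:main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:asymp}]
(1) Let $\cC$ be any cylinder, and in this proof write $r$ for its order, $a=\frac{r+2}{r-2}$, $\beta=\beta_\cC$ and $U=U_\cC(\ve)$. We show that, for all continuous $\phi,\psi$,
\begin{equation}\label{eq:local}
t^a\int_{U_t}\phi\cdot(\psi\circ g_t)\,d\mu=\frac{c_r\beta^{-\frac2{r-2}}}{2\pi|S|}\int_0^\ell\phi(s,0)\psi(s+t,0)\,ds+o(1).
\end{equation}
Taking $\phi=\psi=1$ then gives $\mu(U_t)\approx t^{-a}$. Since $a$ decreases with $r$, part (1) follows from \eqref{eq:main} and \eqref{eq:local}.

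From $G_{yy}=\kappa G$ we get
\begin{equation}\label{eq:G}
G=1+O(|y|^r),\qquad G_y=\frac{q(s)+o(1)}{r-1}\,|y|^{r-2}y.
\end{equation}
We first prove an a priori bound:
\begin{equation}\label{eq:apriori}
g_{[-T,T]}x\subset U\quad\Longrightarrow\quad|y(x)|\ll T^{-\frac2{r-2}}.
\end{equation}
After changing the signs of $y$ and of time, we may assume that $y_0=y(0)>0$ and $y'(0)\ge0$. Then $y$ is nondecreasing for positive time. Since $G_y$ is nondecreasing in $y$, \eqref{eq:geod} gives $y''\gg G_y(s,y_0)$ while the orbit is in $U$. We have $|s'|\approx1$ and $\int_0^\ell G_y(s,y_0)\,ds\gg y_0^{r-1}$. Hence $y'(u)\gg uy_0^{r-1}$ for $u\ge2\ell$, and $y$ doubles within time $O(y_0^{-(r-2)/2})$. Summing a geometric series, the orbit leaves $U$ within time $O(y_0^{-(r-2)/2})$. This proves \eqref{eq:apriori}.

Describe an orbit segment of length $t$ by its midpoint, and rescale it:
$$
\lambda=(\beta t^2)^{-\frac1{r-2}},\qquad Z(u)=y(tu)/\lambda,\quad|u|\le\tfrac12.
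$$
For a segment that stays in $U$, \eqref{eq:apriori} gives $|Z(u)|\ll(\frac12-|u|)^{-2/(r-2)}$. By convexity of $|Z|$, the point $(Z(0),Z'(0))$ then lies in a fixed bounded set. On such a set,
$$
d\mu=(1+o(1))\frac{\lambda^2}{2\pi|S|\,t}\,ds\,dZ\,dZ',\qquad\frac{\lambda^2}t=\beta^{-\frac2{r-2}}t^{-a}.
$$
As long as $Z$ and $Z'$ remain bounded, \eqref{eq:geod} and \eqref{eq:G} give
\begin{equation}\label{eq:rescaled}
s'=1+O(\lambda^2t^{-2}),\qquad Z''=\frac{q(s(tu))+o(1)}{\beta(r-1)}\,|Z|^{r-2}Z.
\end{equation}
As $t\to\infty$, the function $u\mapsto q(s(tu))$ converges weakly to its mean $r(r-1)\beta$. By the Arzel\`a--Ascoli theorem and uniqueness, $Z$ converges to the solution of
\begin{equation}\label{eq:limit}
Z''=r|Z|^{r-2}Z
\end{equation}
with the same initial data, in $C^1$ on compact subsets of its interval of existence.

Let $\Omega\subset\R^2$ be the set of initial data for which the solution of \eqref{eq:limit} exists on $[-\frac12,\frac12]$. For data in $\Omega$, the orbit segment stays in $U$ for large $t$. By \eqref{eq:rescaled}, its endpoints are then within $o(1)$ of the points $(s\mp t/2,0)$ of $\cC$, where $s$ is the coordinate of the midpoint. If the solution blows up inside $(-\frac12,\frac12)$, then the a priori bound fails for large $t$, so the segment leaves $U$. The remaining data form a null set. By dominated convergence, \eqref{eq:local} holds with ${\rm Leb}(\Omega)$ in place of $c_r$.

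To compute this area, we use time and the energy $E=\frac12(Z')^2-|Z|^r$ as coordinates; they preserve area. Each level $E\ne0$ consists of two orbits. Since $\frac12-\frac1r=\frac1{a+1}$, each has lifetime $T_\pm|E|^{-1/(a+1)}$, where $\pm$ is the sign of $E$ and
\begin{align*}
T_+&=\sqrt2\int_0^\infty\frac{dZ}{\sqrt{Z^r+1}}=\frac{\sqrt2}r{\rm B}\big(\tfrac1r,\tfrac12-\tfrac1r\big),\\
T_-&=\sqrt2\int_1^\infty\frac{dZ}{\sqrt{Z^r-1}}=\frac{\sqrt2}r{\rm B}\big(\tfrac12,\tfrac12-\tfrac1r\big).
\end{align*}
Therefore
$$
{\rm Leb}(\Omega)=2\sum_\pm\int_0^\infty\big(T_\pm E^{-\frac1{a+1}}-1\big)_+\,dE=\frac2a\big(T_+^{a+1}+T_-^{a+1}\big)=c_r.
$$

\medskip\noindent
(2) Apply \eqref{eq:main} with $a=1$ and $U=U(\ve)$. Consider first the orbit segments that stay in the flat strip of a cylinder. Such a segment runs from $(s,y)$ to $(s+t+O(t^{-1}),y')$, where $y,y'\in[0,w]$ and $\sin\vt=(y'-y)/t$. Thus $d\vt=(1+o(1))\,dy'/t$. These segments contribute the stated main term, and their total measure is $(\sum\ell w^2+o(1))/(2\pi|S|t)$. By \eqref{eq:Ut}, the rest of $U_t$ has measure at most $(O(\ve)+o(1))/t$. Since $\ve$ is arbitrary, part (2) follows.

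\medskip\noindent
(3) Take Fermi coordinates along a geodesic of a cylinder that has no order. If $\kappa$ had a first nonzero Taylor term $q(s)y^n$, then $n$ would be even and $q\ge0$, and the cylinder would have order $n+2$. So $\kappa\ll|y|^N$ for every $N$. Given $\epsilon>0$, put $\delta=t^{-\epsilon}$. For large $t$, \eqref{eq:geod} and \eqref{eq:hess} give $|y''|\le\delta t^{-2}$ as long as $|y|\le3\delta$. Hence every vector with $|y|\le\delta$ and $|\vt|\le\delta/t$ lies in $U_t$, and
$$
t^{-1-2\epsilon}\ll\mu(U_t)\ll t^{-1}.
$$
Choose $U$ so small that $\phi$ and $\psi$ vanish on it. Then \eqref{eq:main} reads
$$
\rho_{\phi,\psi}(t)=\mu(U_t)\int\phi\,d\mu\int\psi\,d\mu+O(t^{-2+\epsilon}),
$$
and part (3) follows.
\end{proof}

\end{document}
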